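\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{alphcor}[alphthm]{Corollary}
\newtheorem{alphqu}[alphthm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{notation*}{Notation}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Mat}{\mathbb M}
\newcommand{\cP}{\mathcal P}
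\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\omin}{\otimes_{\min}}
\newcommand{\omax}{\otimes_{\max}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[K-theory and II$_1$ factors]{K-theory and II$_1$ factors: failure of injectivity in the K\"unneth formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which von Neumann algebras satisfy the K\"unneth formula in K-theory, both for the minimal and for the maximal tensor product. No II$_1$ factor does: the tensor product identifies classes that the formula keeps apart. We also show that a free group factor and its commutant generate a $C^*$-algebra containing a Fredholm operator of index one.
\end{abstract}

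\maketitle

Taking \emph{tensor products} is one of the basic operations on $C^*$-algebras, and it is important to know what it does to K-theory. For $\alpha\in\{\min,\max\}$ there is an external product
\[
  \times\colon K_*(A)\otimes_\Z K_*(D)\longrightarrow K_*(A\otimes_\alpha D).
\]
One says that $A$ satisfies the \emph{K\"unneth formula} for $\otimes_\alpha$ if, for every $D$, this map is injective and its cokernel is the usual Tor group. When $K_*(A)$ is torsion-free, this just means that the product is bijective. Schochet proved the formula for a large class of nuclear algebras \cite{Sch}, and for group algebras it is closely tied to the Baum--Connes conjecture \cite{CEO}.

We concentrate on von Neumann algebras. Their K-theory is very simple: $K_1$ vanishes and $K_0$ is torsion-free. For a II$_1$ factor $M$, the trace identifies $K_0(M)$ with $\R$. This is why tensoring with II$_1$ factors is used to define K-theory with real coefficients \cite{AAS}.

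\smallskip

The K\"unneth formula is known to fail in general. For the maximal tensor product this comes from the work of Skandalis on groups with property (T) \cite{Ska}. For the minimal one it comes from failures of exactness in K-theory \cite{HLS,CEO}, and Ozawa exhibited such a failure for the von Neumann algebra $\prod_n\Mat_n$ \cite{Oza}. We refer to \cite{Uuy} for an account. These examples all rest on a Kazhdan projection whose class is \emph{not} a sum of products. To recognize it as such, one uses ideals or finite-dimensional quotients.

Tensor products of II$_1$ factors are an interesting test case. The algebra $M\omin N$ is simple and has a unique trace, so there is no evident way to detect additional classes. This suggests the following.

\begin{alphqu}\label{qu}
Which von Neumann algebras satisfy the K\"unneth formula? If $M$ and $N$ are II$_1$ factors, what is the kernel of the product $\R\otimes_\Z\R\to K_0(M\otimes_\alpha N)$?
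\end{alphqu}

\begin{notation*}
Given II$_1$ factors $M,N$ and real numbers $s\in K_0(M)$, $t\in K_0(N)$, we write $\pair st\coloneqq s\times t$.
\end{notation*}

Our first result says that for the minimal tensor product the kernel is as large as the trace allows.

\begin{alphthm}\label{thm:min}
Let $M$ and $N$ be II$_1$ factors. Then
\[
  \pair st=\pair{st}1\quad\text{in }K_0(M\omin N)
\]
for all $s,t\in\R$. The kernel of the product is therefore the kernel of the multiplication $\R\otimes_\Z\R\to\R$.
\end{alphthm}

One might blame this on the lack of exactness of $\omin$. However, injectivity also fails for $\omax$, which is an exact functor.

\begin{alphthm}\label{thm:max}
Let $M$ and $N$ be II$_1$ factors. Then
\[
  \pair{\lambda s}t=\pair s{\lambda t}\quad\text{in }K_0(M\omax N)
\]
for all $s,t\in\R$ and every real algebraic number $\lambda$. In particular, the non-zero element $\sqrt2\otimes1-1\otimes\sqrt2$ lies in the kernel of the product, for every $C^*$-completion of $M\odot N$.
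\end{alphthm}

We are not aware of an earlier example where the product into $K_*(A\omax D)$ is not injective. Theorem~\ref{thm:max} leads to a complete answer to the first part of Question~\ref{qu}.

\begin{alphcor}\label{cor:class}
For a von Neumann algebra $M$ the following are equivalent:
\begin{enumerate}
\item $M$ satisfies the K\"unneth formula for $\omin$;
\item $M$ satisfies the K\"unneth formula for $\omax$;
\item the finite summand of $M$ is a finite direct sum of matrix algebras over abelian von Neumann algebras.
\end{enumerate}
\end{alphcor}

A similar cancellation takes place in the $C^*$-algebra $C^*(M,M')$ generated by a II$_1$ factor and its commutant on $L^2(M)$. Connes showed that this algebra contains the compact operators exactly when $M$ is full \cite{Con}. One may then ask whether its Fredholm operators can have non-zero index.

\begin{alphthm}\label{thm:index}
Let $M$ be either the group factor of a non-elementary torsion-free hyperbolic group, or a full II$_1$ factor with separable predual and non-trivial fundamental group. Then $C^*(M,M')$ contains a Fredholm operator of index one.
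\end{alphthm}

\begin{remark*}
Question~\ref{qu} is a natural one, but we do not know it to have been recorded as a conjecture. Three things are left open here. We do not determine the whole kernel for $\omax$, we do not know whether the product for two II$_1$ factors is surjective, and we do not prove Theorem~\ref{thm:index} for all full factors.
\end{remark*}

To describe the main construction, let
\[
  \cP\coloneqq\prod_{n\geq1}\Mat_{8^n},\qquad \Mat_{8^{n+1}}=\Mat_8\otimes\Mat_{8^n},
\]
and let $\pi_n\colon\cP\to\Mat_{8^n}$ be the coordinate maps. Using the matrix unit $e_{11}\in\Mat_8$, put $f\coloneqq(e_{11},0,0,\ldots)$ and define the shift $\theta\colon\cP\to\cP$ by
\[
  \theta(x_1,x_2,\ldots)\coloneqq(0,\;e_{11}\otimes x_1,\;e_{11}\otimes x_2,\ldots).
\]

\begin{alphthm}\label{thm:key}
There are a separable unital $C^*$-subalgebra $B\subseteq\cP$, with $f\in B$ and $\theta(B)\subseteq B$, and a projection $E\in B\omax B$ such that:
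\begin{enumerate}
\item $(\pi_m\otimes\pi_n)(E)$ has rank one if $m=n$, and is zero otherwise;
\item $[E]=[f]\times[f]+(\theta\otimes\theta)_*[E]$ in $K_0(B\omax B)$.
\end{enumerate}
\end{alphthm}

Informally, $E$ gives a meaning to infinite sums $\sum_n\pair{\sigma_n}{\tau_n}$ in K-theory, and (2) allows us to split off the first term of such a sum. Theorems~\ref{thm:min} and~\ref{thm:max} then follow by writing down a sum whose terms are all equal.

Projections satisfying (1) are the familiar \emph{ghost projections} coming from property (T) \cite{HLS,Oza}. Swindles that move a ghost projection along a tower have also been used before. Kitsios, Schick and Vigolo use one to show that the Dru\c{t}u--Nowak projection of a warped cone vanishes in K-theory \cite{KSV}, and in \cite{OAI} a shift is combined with a rescaling to kill a Bott class. The difficulty in (2) is that it must hold in the maximal norm. We achieve this by making $B$ self-similar.

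\medskip
\noindent\textbf{Structure of the paper.}
In Section~\ref{sec:background} we recall what we need about property (T) and treat the algebras for which the K\"unneth formula holds. Theorem~\ref{thm:key} is proved in Section~\ref{sec:key}. In Section~\ref{sec:consequences} we deduce Theorems~\ref{thm:min} and~\ref{thm:max} and Corollary~\ref{cor:class}. The proof of Theorem~\ref{thm:index} is in Section~\ref{sec:index}.

\section{Background and positive cases}\label{sec:background}

Let $\Lambda$ be a countable group with property (T). There are a finite set $S\subseteq\Lambda$ and $\kappa>0$ such that, in every unitary representation,
\begin{equation}\label{eq:gap}
  \sum_{g\in S}\|g\xi-\xi\|^2\geq\kappa\|\xi\|^2
\end{equation}
for all $\xi$ orthogonal to the invariant vectors. By functional calculus, the full algebra $C^*(\Lambda)$ contains a \emph{Kazhdan projection}, which acts in every representation as the projection onto the invariant vectors \cite{AW}.

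We use three standard facts from \cite[Chapters 1 and 2]{BHV}:
\begin{itemize}
\item the group $\mathbb K^3\rtimes\SL_3(\mathbb K)$ has property (T) for every local field $\mathbb K$;
\item property (T) passes to finite products, lattices and quotients;
\item a countable group has property (T) if and only if all its affine isometric actions on Hilbert spaces have bounded orbits.
\end{itemize}
Let $\cO\coloneqq\F_2[t,t^{-1}]$. The group $\cO^3\rtimes\SL_3(\cO)$ is a lattice in the product of the corresponding groups over $\F_2(\!(t)\!)$ and $\F_2(\!(t^{-1})\!)$. It thus has property (T).

\smallskip

Since the K-theory of a von Neumann algebra $M$ is torsion-free, $M$ satisfies the K\"unneth formula if and only if the product is bijective for every $D$. In particular, a finite direct sum satisfies the formula if and only if each summand does. The following is well known.

\begin{lemma}\label{lem:positive}
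Properly infinite von Neumann algebras and matrix algebras over abelian von Neumann algebras satisfy the K\"unneth formula for both $\omin$ and $\omax$.
\end{lemma}
\begin{proof}
Let $M$ be properly infinite, and choose isometries $v_n\in M$, $n\geq1$, with orthogonal ranges. The endomorphism $\rho(x)\coloneqq\sum_nv_nxv_n^*$ is conjugate to $\id\oplus\rho$ by a partial isometry in $\Mat_2(M)$. This remains true after tensoring with $\id_D$. Hence $\id+(\rho\otimes\id)_*=(\rho\otimes\id)_*$, and $K_*(M\otimes_\alpha D)=0$ for every $D$, including $D=\C$.

A matrix algebra over an abelian algebra is an inductive limit of separable algebras of the same kind. The second case thus follows from \cite{Sch} and the continuity of K-theory.
\end{proof}

\section{A self-similar Kazhdan projection}\label{sec:key}

\subsection{Setup}
For $n\geq1$, let $V_n\coloneqq(\cO/(t^n-1))^3$. We regard $v\in V_n$ as an array of bits $v_{a,k}$, where $v_{a,k}$ is the coefficient of $t^k$ in the coordinate $a\in\{1,2,3\}$. We call $k\in\Z/n$ the \emph{site} of the bit. Then
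\[
  \ell^2(V_n)=\bigotimes_{k\in\Z/n}\C^8,
\]
and we identify $\Mat_{8^n}$ with the operators on this space. In the decomposition $\Mat_{8^{n+1}}=\Mat_8\otimes\Mat_{8^n}$, the first factor is the site $n$ and the second one consists of the sites $0,\ldots,n-1$.

For $r\in\cO$, let $\psi_n(r)\coloneqq(-1)^{r_0}$, where $r_0$ is the coefficient of $t^0$ in the reduction of $r$ modulo $t^n-1$. Given $x,y\in\cO^3$ and $g\in\SL_3(\cO)$, we define unitaries in $\cP$ by letting them act on each $\ell^2(V_n)$ as
\[
  X(x)\delta_v\coloneqq\delta_{v+x},\qquad
  Z(y)\delta_v\coloneqq\psi_n(y\cdot v)\delta_v,\qquad
  U(g)\delta_v\coloneqq\delta_{gv}.
\]
Let $\Lambda$ be the group they generate, and let $B\subseteq\cP$ be its closed linear span. Letting elementary matrices act through a cyclic shift is familiar from Kassabov's expanders \cite{Kas}.

The elements of $\Lambda$ are sequences of real orthogonal matrices. Transposition thus satisfies $g^T=g^{-1}$ on $\Lambda$, and it preserves $B$.

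\begin{lemma}\label{lem:T}
The group $\Lambda$ has property (T).
\end{lemma}
\begin{proof}
We have
\[
  U(g)X(x)U(g)^*=X(gx),\qquad U(g)Z(y)U(g)^*=Z((g^T)^{-1}y).
\]
So $\Lambda_X\coloneqq\{X(x)U(g)\}$ and $\Lambda_Z\coloneqq\{Z(y)U(g)\}$ are quotients of $\cO^3\rtimes\SL_3(\cO)$, and they have property (T). Moreover,
\[
  Z(y)X(x)=C(y\cdot x)X(x)Z(y),
\]
where $C(r)\coloneqq(\psi_n(r))_n$ is central. Every element of $\Lambda$ can hence be written as $C(r)X(x)Z(y)U(g)$, and $C(r)$ is the commutator of $Z(re_1)$ and $X(e_1)$. This shows that every element is a product of six elements of $\Lambda_X\cup\Lambda_Z$. In an affine isometric action on a Hilbert space, $\Lambda_X$ and $\Lambda_Z$ have bounded orbits, and therefore so does $\Lambda$.
\end{proof}

For $k\in\Z$, the unitary $X(t^ke_a)$ flips the bit $v_{a,k}$, while $Z(t^{-k}e_a)$ multiplies by $(-1)^{v_{a,k}}$. Letting $a$ vary, we obtain:

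\begin{lemma}\label{lem:sites}
For every fixed $k\in\Z$, the algebra $B$ contains the unital copy of $\Mat_8$ that acts in each $\ell^2(V_n)$ on the site $k\bmod n$. In particular, the $\pi_n$ are irreducible representations of $\Lambda$ of distinct dimensions.
\end{lemma}

\subsection{The projection}
We define $E\in B\omax B$ as the image of the Kazhdan projection under the homomorphism $C^*(\Lambda)\to B\omax B$ given by $g\mapsto g\otimes g$.

Since the $\pi_n$ are real, Schur's lemma shows that $(\pi_m\otimes\pi_n)(E)=0$ for $m\neq n$. For $m=n$ we get the projection onto the vector $\sum_v\delta_v\otimes\delta_v$. This proves part (1) of Theorem~\ref{thm:key}. We write $\Omega\coloneqq(\pi_1\otimes\pi_1)(E)\in\Mat_8\otimes\Mat_8$.

The point of the next lemma is that $E$ only depends on the algebra $B$ and its transposition.

\begin{lemma}\label{lem:central}
Let $\rho,\rho'$ be commuting unital representations of $B$. In the associated representation of $B\omax B$, the range of $E$ consists of the vectors $\xi$ such that
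\begin{equation}\label{eq:central}
  \rho(b)\xi=\rho'(b^T)\xi
\end{equation}
for all $b\in B$. For fixed $\xi$, the elements $b$ satisfying \eqref{eq:central} form a closed subalgebra.
\end{lemma}
\begin{proof}
These elements form a closed subspace. If $b$ and $c$ belong to it, then
\[
  \rho(bc)\xi=\rho(b)\rho'(c^T)\xi=\rho'(c^T)\rho'(b^T)\xi=\rho'((bc)^T)\xi .
\]
For $g\in\Lambda$, condition \eqref{eq:central} says that $\rho(g)\rho'(g)\xi=\xi$. The first claim follows because $\Lambda$ spans a dense subspace of $B$.
\end{proof}

\subsection{Self-similarity}
Separating the first coordinate gives an identification $\cP=\Mat_8\oplus(\Mat_8\otimes\cP)$, which respects transposition.

\begin{proposition}\label{prop:selfsimilar}
Under this identification, $B=\Mat_8\oplus(\Mat_8\otimes B)$.
\end{proposition}
\begin{proof}
Let $z\coloneqq(1,0,0,\ldots)\in\cP$. The element $(\pi_1\otimes\id)(E)\in\Mat_8\otimes B$ has coordinates $(\Omega,0,0,\ldots)$. Applying the trace of $\Mat_8$ to the first tensor factor yields a non-zero multiple of $z$. Thus $z\in B$ and $B=\Mat_8\oplus B'$, where $B'$ is the image of $B$ under
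\[
  b\longmapsto b'\coloneqq(\pi_{n+1}(b))_{n\geq1}\in\Mat_8\otimes\cP .
\]
We have to show that $B'=\Mat_8\otimes B$.

Let $L\subseteq\Mat_8\otimes\cP$ be generated by the three copies of $\Mat_8$ that act in each $\ell^2(V_{n+1})$ on the sites $0$, $n-1$ and $n$, respectively. Modulo $n+1$ these are the sites $0,-2,-1$, so $L\subseteq B'$ by Lemma~\ref{lem:sites}. Modulo $n$ the first two are the sites $0,-1$, while the third copy is $\Mat_8\otimes1$. Hence also $L\subseteq\Mat_8\otimes B$. Since $L$ contains $\Mat_8\otimes1$, it suffices to find a generating set of $\Lambda$ whose elements $g$ satisfy
\begin{equation}\label{eq:seam}
  g'=l_g(1\otimes g)\quad\text{for some unitary }l_g\in L.
\end{equation}

The ring $\cO$ is Euclidean, so $\SL_3(\cO)$ is generated by the elementary matrices $\epsilon_{ab}(r)$, $a\neq b$. By the relation $[\epsilon_{ab}(r),\epsilon_{bc}(r')]=\epsilon_{ac}(rr')$, it is enough to take $r\in\{1,t,t^{-1}\}$. Thus $\Lambda$ is generated by the corresponding $U(\epsilon_{ab}(r))$, together with the $X(e_a)$ and $Z(e_a)$. The latter act on the site $0$ and satisfy \eqref{eq:seam} with $l_g=1$.

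Fix $a\neq b$, and let $c(k,l)$ be the operator that adds the bit $v_{b,k}$ to the bit $v_{a,l}$. These are commuting involutions, and on $\ell^2(V_n)$ we have
\[
  U(\epsilon_{ab}(t^j))=\prod_{k\in\Z/n}c(k,k+j).
\]
Comparing the products over $\Z/(n+1)$ and over $\Z/n$, we see that \eqref{eq:seam} holds if the $n$-th coordinate of $l_g$ is
\[
  \begin{cases}
    c(n,n) & \text{for } j=0,\\
    c(n-1,0)\,c(n-1,n)\,c(n,0) & \text{for } j=1,\\
    c(0,n-1)\,c(n,n-1)\,c(0,n) & \text{for } j=-1.
  \end{cases}
\]
Finally, $c(k,l)=\tfrac12(1+Z+X-ZX)$, where $Z$ is the sign of $v_{b,k}$ and $X$ is the flip of $v_{a,l}$. This formula is also valid for $k=l$, and it shows that $l_g\in L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Proposition~\ref{prop:selfsimilar} shows that $f\in B$ and $\theta(B)\subseteq B$. Only (2) remains to be proved. Applying \eqref{eq:central} to $z=z^T$, we see that
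\[
  E\leq z\otimes z+(1-z)\otimes(1-z).
\]
The component of $E$ in the first summand is $\Omega$. The second summand is
\[
  (\Mat_8\otimes B)\omax(\Mat_8\otimes B)=(\Mat_8\otimes\Mat_8)\otimes(B\omax B).
\]
Consider a faithful unital representation of it. By Lemma~\ref{lem:central}, the range of $E$ consists of the vectors that satisfy \eqref{eq:central} both for $b\in\Mat_8\otimes1$ and for $b\in1\otimes B$. The first condition describes the range of $\Omega\otimes1$. By Lemma~\ref{lem:central} again, the second describes the range of $1\otimes E$. Therefore
\[
  E=\Omega\oplus(\Omega\otimes E).
\]
The projection $\Omega$ has rank one, so it is equivalent to $e_{11}\otimes e_{11}$ in $\Mat_8\otimes\Mat_8$. The two summands are thus equivalent to $f\otimes f$ and $(\theta\otimes\theta)(E)$, respectively.
\end{proof}

\section{Consequences of Theorem~\ref{thm:key}}\label{sec:consequences}

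\subsection{Infinite sums in K-theory}
Let $M$ and $N$ be II$_1$ factors. Let $\cS$ be the group of real sequences $\sigma=(\sigma_n)_{n\geq1}$ with $\sum_n8^n|\sigma_n|<\infty$, and write $\sigma^+\coloneqq(\sigma_2,\sigma_3,\ldots)$. Sequences are multiplied termwise.

\begin{proposition}\label{prop:sum}
There is a biadditive map $G\colon\cS\times\cS\to K_0(M\omax N)$ such that
\begin{equation}\label{eq:shift}
  G(\sigma,\tau)=\pair{\sigma_1}{\tau_1}+G(\sigma^+,\tau^+).
\end{equation}
Moreover, every bounded sequence of integers $d$ satisfies
\begin{equation}\label{eq:digits}
  G(d\sigma,\tau)=G(\sigma,d\tau)\quad\text{in }K_0(M\omin N).
\end{equation}
\end{proposition}
\begin{proof}
We use the unnormalized trace on matrices over $M$. For $\sigma\geq0$ and $k$ large enough, there is a normal $*$-homomorphism $\varphi_\sigma\colon\cP\to\Mat_k(M)$ that sends the minimal projections of the $n$-th block to projections of trace $\sigma_n$.

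Any two such homomorphisms $\varphi,\varphi'$ are conjugate by a partial isometry in a matrix algebra over $M$. Indeed, let $e^{(n)}_{ij}$ be the matrix units of $\cP$, and choose partial isometries $v_n$ from $\varphi(e^{(n)}_{11})$ to $\varphi'(e^{(n)}_{11})$. Then the strongly convergent sum
\[
  \sum_{n,i}\varphi'(e^{(n)}_{i1})\,v_n\,\varphi(e^{(n)}_{1i})
\]
does the job. Using the same notation for $N$, we obtain a well-defined class
\[
  G(\sigma,\tau)\coloneqq(\varphi_\sigma\otimes\varphi_\tau)_*[E]\qquad(\sigma,\tau\geq0).
\]
Since $\varphi_\sigma\oplus\varphi_{\sigma'}$ is a valid choice for $\varphi_{\sigma+\sigma'}$, the map $G$ is additive in each variable. It thus extends to $\cS\times\cS$.

The projection $\varphi_\sigma(f)$ has trace $\sigma_1$, and $\varphi_\sigma\circ\theta$ is a valid choice for $\varphi_{\sigma^+}$. So \eqref{eq:shift} is the image of the identity in Theorem~\ref{thm:key}(2).

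The representation $\bigoplus_{m,n}\pi_m\otimes\pi_n$ of $\cP\omin\cP$ is faithful. By Theorem~\ref{thm:key}(1), the image of $E$ in this algebra is hence annihilated by $1_I\otimes1_J$ whenever $I$ and $J$ are disjoint sets of indices. It follows that $G(1_I\sigma,1_J\tau)$ vanishes in $K_0(M\omin N)$. In that group we then have
\[
  G(1_I\sigma,\tau)=G(1_I\sigma,1_I\tau)=G(\sigma,1_I\tau)
\]
for every $I$. This gives \eqref{eq:digits}, because $d$ is a finite integer combination of indicator functions.
\end{proof}

\subsection{Failure of injectivity}
For the minimal tensor product, we run a swindle along the expansion of $t$ in base $256$.

\begin{proof}[Proof of Theorem~\ref{thm:min}]
We work in $K_0(M\omin N)$. By biadditivity, we may assume that $0\leq t<1$. Let $\tau_n$ be the fractional part of $256^{n-1}t$, and let $h_n\coloneqq16^{-(n-1)}$. Then $h\in\cS$, and
\[
  h^+=h/16,\qquad \tau^+=256\,\tau-d,
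\]
where $d$ is a sequence with values in $\{0,\ldots,255\}$. Consider the class
\[
  x\coloneqq G(sh,\tau h)-G(s\tau h,h).
\]
Note that $\tau^+h^+=16\tau h-dh^+$. Applying \eqref{eq:shift} to both terms, we find
\begin{align*}
  x={}&\pair st-\pair{st}1\\
     &+G(sh/16,\,16\tau h)-G(16s\tau h,\,h/16)\\
     &-G(sh^+,dh^+)+G(dsh^+,h^+).
\end{align*}
The second line equals $x$ by biadditivity, and the third line vanishes by \eqref{eq:digits}. Hence $\pair st=\pair{st}1$.

This shows that the product factors through the multiplication $\R\otimes_\Z\R\to\R$. The kernels are equal because the product trace takes the value $r$ on $\pair r1$.
\end{proof}

For the maximal tensor product, \eqref{eq:digits} is not available. We use Galois conjugation in place of the digits.

\begin{proof}[Proof of Theorem~\ref{thm:max}]
Let $K\coloneqq K_0(M\omax N)\otimes_\Z\Z[i]$, which contains $K_0(M\omax N)$. We extend $\pair\cdot\cdot$ and $G$ to $\Z[i]$-bilinear maps with values in $K$, defined on complex numbers and complex sequences. The first of these gives an additive map
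\[
  w\longmapsto\langle w\rangle\in K
\]
on the commutative ring $T\coloneqq\C\otimes_{\Z[i]}\C=\C\otimes_{\Q(i)}\C$.

We claim that if $a,b\in\C$ have absolute value less than $1/8$, then
\begin{equation}\label{eq:fixed}
  (a\otimes b)w=w\quad\Longrightarrow\quad\langle w\rangle=0.
\end{equation}
To see this, define an additive map $g\colon T\to K$ by
\[
  g(x\otimes y)\coloneqq G\bigl((a^{n-1}x)_n,(b^{n-1}y)_n\bigr).
\]
By \eqref{eq:shift}, we have $g(w)=\langle w\rangle+g((a\otimes b)w)$ for all $w\in T$. This proves \eqref{eq:fixed}.

Now let $F\subseteq\C$ be a finite Galois extension of $\Q(i)$ containing $\lambda$. There is a ring isomorphism
\[
  F\otimes_{\Q(i)}F\longrightarrow\prod_{\gamma\in\Gal(F/\Q(i))}F;\qquad
  x\otimes y\longmapsto(\gamma(x)y)_\gamma .
\]
Let $w_\gamma\in F\otimes_{\Q(i)}F\subseteq T$ be the minimal idempotents, and fix $\gamma\neq\id$. Since $\gamma$ fixes $i$, it is not complex conjugation either. The absolute values $|\cdot|$ and $|\gamma(\cdot)|$ on $F$ are therefore inequivalent, and there is $a\in F$ with $|a|<1<|\gamma(a)|$. Passing to a power, we may assume that $|a|<1/8$ and $|\gamma(a)|>8$. With $b\coloneqq\gamma(a)^{-1}$ we have $(a\otimes b)w_\gamma=w_\gamma$. By \eqref{eq:fixed}, the map $\langle\cdot\rangle$ vanishes on the whole ideal $Tw_\gamma$.

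Finally, $\lambda\otimes1-1\otimes\lambda$ is annihilated by $w_{\id}$. Hence
\[
  \lambda s\otimes t-s\otimes\lambda t=(s\otimes t)(\lambda\otimes1-1\otimes\lambda)\in\sum_{\gamma\neq\id}Tw_\gamma,
\]
which proves the identity. The last assertion follows because every $C^*$-completion of $M\odot N$ is a quotient of $M\omax N$.
\end{proof}

As a result, tensoring with a II$_1$ factor can destroy classes of infinite order.

\begin{corollary}
There are a $C^*$-algebra $A$ and a class of infinite order in $K_1(A)$ that vanishes in $K_1(A\omax N)$ for every II$_1$ factor $N$.
\end{corollary}
\begin{proof}
Fix a II$_1$ factor $M$, and let $A$ be the mapping cone of $\C\to M$. The inclusion of the suspension of $M$ induces a map $j\colon\R=K_0(M)\to K_1(A)$ with kernel $\Z$. Thus $j(\sqrt2)$ has infinite order. By naturality of the product and Theorem~\ref{thm:max}, we have $j(\sqrt2)\times1=j(1)\times\sqrt2=0$.
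\end{proof}

\subsection{The classification}
It remains to treat algebras of type I. Here it is surjectivity that fails, by a variant of Ozawa's argument \cite{Oza}.

\begin{proof}[Proof of Corollary~\ref{cor:class}]
By Lemma~\ref{lem:positive}, condition (3) implies (1) and (2). Suppose that (3) fails. Passing to a direct summand, we may assume that $M$ is either of type II$_1$, or finite of type I with homogeneous summands of unbounded degree.

In the first case, $M$ contains a unital copy of the hyperfinite II$_1$ factor $\cR$. Any tracial state on $M$ splits the map $K_0(\cR)\to K_0(M)$. So $\sqrt2\otimes1-1\otimes\sqrt2$ is non-zero in $K_0(M)\otimes K_0(\cR)$. By Theorem~\ref{thm:max} and naturality, it vanishes in $K_0(M\otimes_\alpha\cR)$.

In the second case, choose distinct non-zero homogeneous summands $\Mat_{d_m}\otimes A_m$ of $M$, with $A_m$ abelian and $d_m\geq8^m$. Embedding $\Mat_{8^m}$ as a corner of $\Mat_{d_m}$ gives a homomorphism $\varphi\colon\cP\to M$. A character of $A_m$ gives a homomorphism $\chi_m\colon M\to\Mat_{d_m}$. With every $x\in K_0(M\otimes_\alpha B)$ we associate the infinite integer matrix
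\[
  \bigl((\chi_m\otimes\pi_n)_*x\bigr)_{m,n\geq1}.
\]
If $x$ is in the image of the product, then this matrix has finite rank. For $x=(\varphi\otimes\id)_*[E]$ it is the identity matrix, by Theorem~\ref{thm:key}(1). Hence the product is not surjective.
\end{proof}

\section{An operator of index one}\label{sec:index}

For a II$_1$ factor $(M,\tr)$, let $L_x$ and $R_x$ denote left and right multiplication by $x\in M$ on $L^2(M)$. These operators generate $C^*(M,M')$. We need a form of spectral gap that is uniform along a sequence of corners.

\begin{definition}\label{def:corners}
We say that $M$ has \emph{uniformly full corners} if there are $\lambda\in(0,\frac12]$, $k\geq1$ and $c>0$ with the following property. For every $n\geq1$ and every projection $q\in M$ of trace $\lambda^n$, there are unitaries $u_1,\ldots,u_k\in qMq$ such that
\begin{equation}\label{eq:corner}
  \sum_{a=1}^k\|u_ax-xu_a\|_2^2\geq c\|x\|_2^2\quad\text{for all $x\in qMq$ with $\tr(x)=0$.}
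\end{equation}
\end{definition}

Projections of equal trace are unitarily conjugate, so it is enough to check one $q$ for each $n$.

\begin{proposition}\label{prop:index}
If $M$ has uniformly full corners, then $C^*(M,M')$ contains a coisometry with one-dimensional kernel.
\end{proposition}
\begin{proof}
Choose orthogonal projections $p_n\in M$ of trace $\lambda^n$, $n\geq1$, and let $p\coloneqq\sum_np_n$. Let $u_{a,n}\in p_nMp_n$ satisfy \eqref{eq:corner}, and put $u_a\coloneqq\sum_nu_{a,n}$. Choosing unital embeddings $\Mat_{8^n}\subseteq p_nMp_n$ gives a homomorphism $\varphi\colon\cP\to pMp$. Let $\Lambda$ be the group of Section~\ref{sec:key}, with $S$ and $\kappa$ as in \eqref{eq:gap}. We consider the positive operator
\[
  H\coloneqq(1-L_pR_p)+\sum_{a=1}^k|L_{u_a}-R_{u_a}|^2+\sum_{g\in S}|L_{\varphi(g)}-R_{\varphi(g)}|^2 .
\]

The operator $H$ preserves each of the subspaces $p_mL^2(M)p_n$, and $H\geq1$ on the orthogonal complement of their sum. For $m\neq n$, the conjugation action of $\Lambda$ on $p_mL^2(M)p_n$ is a multiple of $\pi_m\otimes\overline{\pi_n}$. By Lemma~\ref{lem:sites} it has no invariant vectors, so $H\geq\kappa$ there. On $p_nL^2(M)p_n$, the operator $H$ kills $p_n$, and $H\geq c$ on its orthogonal complement. Thus $0$ is isolated in the spectrum of $H$. It follows that $C^*(M,M')$ contains the projection $P$ onto the closed span of the orthonormal vectors $\xi_n\coloneqq\lambda^{-n/2}p_n$.

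Choose partial isometries $w_n\in M$ with $w_n^*w_n=p_{n+1}$ and $w_nw_n^*\leq p_n$, and let $w\coloneqq\sum_nw_n$. Then $L_wR_{w^*}\xi_1=0$, while
\[
  PL_wR_{w^*}\xi_{n+1}=\lambda^{-(n+1)/2}P(w_nw_n^*)=\lambda^{-(n+1)/2}\lambda\,p_n=\lambda^{1/2}\xi_n .
\]
Hence $\lambda^{-1/2}PL_wR_{w^*}P+(1-P)$ is a coisometry with kernel $\C\xi_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
By Proposition~\ref{prop:index}, it suffices to show that $M$ has uniformly full corners.

Suppose first that $M$ is full and has non-trivial fundamental group. By \cite[Theorem 2.1]{Con}, inequality \eqref{eq:corner} holds for $q=1$ and suitable unitaries. Choose $\lambda\leq\frac12$ in the fundamental group. All corners of trace $\lambda^n$ are isomorphic to $M$, so the same $k$ and $c$ work for all of them.

Now let $M=L(\Gamma)$, with $\Gamma$ non-elementary, torsion-free and hyperbolic. By \cite{Kap}, $\Gamma$ contains a malnormal free subgroup $F_2$ of rank two. Let $N\coloneqq L(F_2)$, and let $q\in N$ have trace $2^{-n}$. By Voiculescu's formula \cite{Voi}, we have $qNq\cong L(F_r)$ with $r=1+4^n$. Let $u_1,u_2$ be two of the free generators of $F_r$. The free group $\langle u_1,u_2\rangle$ acts by conjugation on
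\[
  L^2(qMq)\ominus\C q\;\cong\;\ell^2(F_r\smallsetminus\{1\})\ \oplus\ q\,\ell^2(\Gamma\smallsetminus F_2)\,q .
\]
The first summand is a permutation representation with cyclic stabilizers. By malnormality, $F_2\times F_2$ acts freely on $\Gamma\smallsetminus F_2$, so the second summand is a multiple of $qL^2(N)\otimes L^2(N)q$. Being a normal $L(F_r)$-module, $qL^2(N)$ is contained in a multiple of the regular representation, and Fell's absorption principle applies. Both summands are thus weakly contained in the regular representation of $\langle u_1,u_2\rangle$.

In the regular representation, $u_1+u_1^*+u_2+u_2^*$ has norm $2\sqrt3$ \cite{Kes}. Hence \eqref{eq:corner} holds with $\lambda=\frac12$, $k=2$ and $c=4-2\sqrt3$.
\end{proof}

\begin{remark}
It is essential to use the whole factor. Consider instead the $C^*$-algebra generated by the left and right regular representations of $F_2$. Its quotient by the compact operators is $C^*_r(F_2\times F_2)$ \cite{AO}. As $F_2\times F_2$ is K-amenable \cite{Cun}, every $K_1$-class of this quotient lifts to the full group algebra. The index map therefore vanishes, and all Fredholm operators in that algebra have index zero.
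\end{remark}

\end{document}
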